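# On the Exponent of Finding Narrow Proofs

Claude

*Autonomous unpublished manuscript*

We study the time needed to decide whether a 3-CNF formula $\Gamma$ has a resolution refutation of width $k$. For every $k\ge3$ and $\varepsilon>0$ we prove, unconditionally, that time $O(\|\Gamma\|^{k-\varepsilon})$ does not suffice, even on random access machines. The previous exponent was $(k-3)/12$, for Turing machines. The problem can be solved with exponent $k+1$, and a lower bound with any exponent above $k$ would rule out almost linear time algorithms for 3-SAT.

Our bound remains true when all negative instances require polynomially large width. The same reduction shows that approximating width within a factor $n^{1-\varepsilon}$ is EXPTIME-hard, and PSPACE-hard for regular resolution. It also yields formulas of width $k$ all of whose refutations have length $\|\Gamma\|^{k-\varepsilon}$ or more.

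## 1. Introduction

The *width* of a resolution refutation is the largest number of literals in one of its clauses. Short refutations can be made narrow [7], and narrow refutations can be found by brute force, because $n$ variables admit only $O(n^k)$ clauses of width at most $k$. We ask how much of this search can be avoided. Throughout, $\|\Gamma\|$ is the number of clauses of $\Gamma$ and $n\le3\|\Gamma\|$ is its number of variables.

| Resolution width-$k$ problem | |
|---|---|
| *Input*: | A 3-CNF formula $\Gamma$. |
| *Question*: | Can $\Gamma$ be refuted in width at most $k$? |

Berkholz [8] proved that for $k\ge15$ multi-tape Turing machines cannot solve this problem in time $O(\|\Gamma\|^{(k-3)/12})$. To our knowledge this is the best previous bound. His proof starts from the pebble games of Adachi, Iwata and Kasai [1]. Unconditional bounds with an exponent linear in $k$ are also known for existential pebble games [9] and, recently, for Weisfeiler–Leman equivalence [18]. Our first theorem raises the exponent to $k$.

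**Theorem 1.** *For every $k\ge3$ and $\varepsilon>0$, the resolution width-$k$ problem cannot be decided in time $O(\|\Gamma\|^{k-\varepsilon})$ on deterministic word RAMs, and hence not on multi-tape Turing machines.*

The range of $k$ is best possible, since width 2 amounts to 2-SAT and takes linear time. The exponent is within 1 of the upper bound. We do not close this remaining gap, and the second item below shows what a better lower bound would entail.

**Proposition 2.** *Let $k\ge3$. On a word RAM, the resolution width-$k$ problem can be decided*

1. *in time $O(n^{k+1})$, and*
2. *in time $\|\Gamma\|^{k(1+\eta)+o(1)}$, provided that 3-SAT can be decided in time $O(\|\Gamma\|^{1+\eta})$.*

The reduction of [8] is tuned to one exact value of the width, so it leaves open whether width is easy to estimate. Call a formula *$K$-hard* if it has no refutation of width at most $K$ and no refutation of length at most $2^K$. Theorem 1 follows from a gap version.

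**Theorem 3.** *Let $k\ge3$, $0<\delta<1$ and $1\le\tau<(1-\delta)k$. No deterministic word RAM running in time $O(\|\Gamma\|^\tau)$ distinguishes, for all sufficiently large 3-CNF formulas $\Gamma$, those refutable in width $k$ from those that are $\|\Gamma\|^\delta$-hard.*

When $k$ is part of the input, the problem is EXPTIME-complete, and its variant for regular resolution is PSPACE-complete [8]. We show that both kinds of hardness persist for nearly the largest possible gap.

**Theorem 4.** *Let $0<\varepsilon<1/2$. It is* EXPTIME*-hard to distinguish 3-CNF formulas $\Gamma$ with a refutation of width at most $\|\Gamma\|^\varepsilon$ from $\|\Gamma\|^{1-\varepsilon}$-hard formulas. If the narrow refutation is required to be regular, the problem is* PSPACE*-hard.*

Thus, for no $\varepsilon>0$ does a polynomial time algorithm approximate the minimum width within a factor $n^{1-\varepsilon}$. The factor $n$ is trivial.

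Finally, the reduction shows that the bound $O(n^k)$ on the length of width-$k$ refutations has the right exponent.

**Theorem 5.** *For every $k\ge3$ and $\varepsilon>0$ there is a $\delta>0$ such that for all large $m$ some 3-CNF formula with $m$ clauses has the following properties.*

- *It has a refutation of width $k$.*
- *Every refutation of width at most $m^\delta$, or of length at most $2^{m^\delta}$, has depth at least $m^{k-\varepsilon}$.*

*In particular, every refutation, of whatever width, has length at least $m^{k-\varepsilon}$.*

Section 2 derives the complexity bounds from two main lemmas. Section 3 outlines the reduction and credits the ideas it borrows. Sections 4 and 5 carry it out. Section 6 proves Theorem 5 and compares it with earlier bounds. The simulation of RAMs is in the appendix.

## 2. Definitions and Proof of the Main Theorems

### 2.1. Resolution and Machines

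Clauses are sets of literals, and we often write them as implications. The resolution rule on $X$ derives $\gamma\cup\gamma'$ from $\gamma\cup\{X\}$ and $\gamma'\cup\{\neg X\}$. A *refutation* derives the empty clause. Its *length* is its number of clauses, and its *depth* is the number of arcs on a longest path of its dag. It is *regular* if no path resolves twice on one variable. In upper bounds we allow weakening, which can be removed without increasing width or destroying regularity. Unit clauses on fresh variables are of no use in a refutation, so we may *pad* a formula to any larger size.

A *word RAM* of word length $w$ has a finite program, finitely many registers and $2^w$ memory words. Its instructions are loads, stores, conditional jumps and the usual arithmetic and Boolean operations. Algorithms on formulas have $w=O(\log\|\Gamma\|)$. They may use finitely many further word operations computable in time $\mathrm{poly}(w)$.

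### 2.2. Cube Programs

A *cube program* $P$ consists of a dimension $L\ge1$, a finite set of predicates, a goal predicate $g$, and a finite set of rules. Its *atoms* are the expressions $q(z)$, where $q$ is a predicate and $z\in\{0,1\}^L$. Every rule applies to all $z$ and has one of the forms
$$
q(z)\leftarrow z_j=\beta\quad\text{(test rule)},\qquad
q(z)\leftarrow q_0(z\oplus e_0)\wedge q_1(z\oplus e_1)\quad\text{(step rule)}.
$$
Here $j\in[L]$, $\beta\in\{0,1\}$, and $e_0,e_1\in\{0,1\}^L$ are fixed *masks*. We call $q$ the *head* of the rule. The size $|P|$ is $L$ plus the number of predicates and rules.

The *height* of an atom is the least height of a derivation tree for it, or $\infty$ if there is none. An atom has height 0 exactly if a test rule yields it. We let $h(P)$ be the height of $g(0^L)$, and $P$ *accepts* if $h(P)<\infty$. The program is *acyclic* if the arcs $q\to q_0$ and $q\to q_1$ of its step rules form no cycle.

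Cube programs can evaluate a circuit of NAND gates on $z$. For each wire $\omega$ and bit $\beta$, take a predicate $[\omega,\beta]$. Use test rules for the input wires, and for each gate use one step rule with zero masks for each of the four rows of its truth table.

It follows that acceptance of acyclic programs is PSPACE-hard. Given a quantified Boolean formula in $z_1,\dots,z_L$, let $q_{L+1}$ say that its matrix is true. If $z_j$ is universal, derive $q_j(z)$ from both $q_{j+1}(z)$ and $q_{j+1}(z')$, where $z'$ is $z$ with bit $j$ flipped. If $z_j$ is existential, derive it from either one. The goal is $q_1$.

### 2.3. Proof of the Main Theorems

**Lemma 6** (First Main Lemma)**.** *Given a RAM program $M$, numbers $w,t$ in unary, and an input $x$ that fits into one word, one can compute in polynomial time a cube program of dimension $t+O(\log w)$ that accepts if, and only if, $M$ with word length $w$ accepts $x$ within $2^t$ steps.*

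In particular, acceptance of cube programs is EXPTIME-hard.

**Lemma 7** (Second Main Lemma)**.** *For every $\eta>0$ there are a constant $c$ and an algorithm with the following properties. Given a cube program $P$ of dimension $L$ and integers $k\ge3$ and $K\ge1$, it outputs a 3-CNF formula $\Gamma$. Both $\|\Gamma\|$ and the running time are at most*
$$(k|P|)^c\,\bigl(2^{L/k}K\bigr)^{1+\eta}.$$

1. *If $P$ accepts, then $\Gamma$ has a refutation of width at most $k$. If $P$ is also acyclic, this refutation is regular.*
2. *Every refutation of $\Gamma$ of width at most $K$, or of length at most $2^K$, has depth at least $h(P)/(66K)$. In particular, if $P$ does not accept, then $\Gamma$ is $K$-hard.*

*Proof of Theorem 3.* Suppose that $\mathbb A$ is such an algorithm. Increasing $\delta$ slightly, we may assume that it is rational. Choose a rational $\theta$ with $1/((1-\delta)k)<\theta<1/\tau$. Then $1/k+\delta\theta<\theta$, so there is an $\eta>0$ with $(1/k+\delta\theta)(1+\eta)<\theta$.

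We diagonalize with a RAM $\mathbb D$, which is run with word length $\ell^2$ on inputs $x$ of length $\ell$. It reads $x$ as a program $M$ followed by padding. It computes the program $P$ of Lemma 6 for $M$, $x$, $w=\ell^2$ and $t=\ell$. Then it computes the formula $\Gamma$ of Lemma 7 for
$$m=2^{\lceil\theta\ell\rceil},\qquad K=\lceil m^\delta\rceil .$$
For large $\ell$, the size of $\Gamma$ and the time to construct it are at most $\mathrm{poly}(\ell)\,2^{(1/k+\delta\theta)(1+\eta)\ell}\le m$. The machine pads $\Gamma$ to $m$ clauses, simulates $\mathbb A$ on it, and gives the opposite answer.

Each instruction of $\mathbb A$ can be simulated by $\mathrm{poly}(\ell)$ usual instructions. Hence $\mathbb D$ halts after $\mathrm{poly}(\ell)\,m^\tau=o(2^\ell)$ steps. Let $x$ be the program of $\mathbb D$ with a long padding. Then $\mathbb D$ accepts $x$ if, and only if, $P$ accepts. By Lemma 7 this holds if, and only if, $\mathbb A$ accepts $\Gamma$, which means that $\mathbb D$ rejects $x$. This is a contradiction. □

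*Proof of Theorem 1.* We may assume $\varepsilon\le1$. Apply Theorem 3 with $\tau=k-\varepsilon$ and $\delta=\varepsilon/(2k)$. □

*Proof of Theorem 4.* Given $P$, apply Lemma 7 with $\eta=\varepsilon$, $k=L+2$ and $K=\lceil m^{1-\varepsilon}\rceil$, where $m=|P|^a$. The formula has at most $16(3|P|^2)^c\,m^{1-\varepsilon^2}$ clauses. For a sufficiently large constant $a$, this is at most $m$, and also $k\le m^\varepsilon$. Pad the formula to $m$ clauses. The claims follow because acceptance is EXPTIME-hard for cube programs and PSPACE-hard for acyclic ones. □

These bounds also hold for inputs promised to be unsatisfiable. Before padding, add on fresh variables an unsatisfiable $K$-hard Tseitin formula with $O(K)$ clauses [7, 21]. A refutation of the union needs only one of its two parts.

*Proof of Proposition 2.* (1) For every clause $\gamma$ of width at most $k+1$, take a proposition saying that some subclause of $\gamma$ has a width-$k$ derivation. The true propositions form the least model of the following Horn rules:

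- the clauses of $\Gamma$ hold;
- $\gamma$ implies $\gamma\cup\{l\}$ for every literal $l$, whenever $|\gamma|\le k$;
- $\gamma\cup\{X\}$ and $\gamma\cup\{\neg X\}$ together imply $\gamma$, whenever $|\gamma|\le k$.

There are $O(n^{k+1})$ rules, and the least model can be computed in linear time [12].

(2) A width-$k$ refutation needs only $O(n^k)$ lines. Annotate each line either as an axiom or with the numbers and copies of two earlier lines from which it follows. Each inference can be checked by a circuit of polylogarithmic size. A sorting network checks that the copies agree with the originals and that the axioms occur in $\Gamma$. This verifier translates, in time $\|\Gamma\|^{k+o(1)}$, into a 3-CNF formula that is satisfiable exactly if the refutation exists. □

## 3. Proof Techniques and Outline

Following the game view of width [3], we speak of Spoiler, who builds a refutation, and Duplicator, who obstructs him. A *position* $p$ is a set of literals, and $\neg p$ is the clause of their negations. Spoiler *can reach* one of $p_1,\dots,p_s$ from $p$ if $\neg p$ has a width-$k$ derivation from $\Gamma$ and $\neg p_1,\dots,\neg p_s$.

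The formula describes a small directed graph whose vertices we call *names*. A name may be labelled with an atom, which is thereby claimed to be underivable. For every step rule with that head, the name must point to a name labelled with one of the two premises. One name is labelled $g(0^L)$. If $P$ accepts, Spoiler follows pointers until a test rule exposes a false claim.

There are far fewer names than atoms. Still, as long as Spoiler remembers few names, Duplicator can point to an unused one and label it as she needs. This gives the gap.

As in [1, 8], an address $z$ is cut into $k$ digits, and Spoiler holds one literal per digit. The difficulty is that he has no literal to spare, neither for following a pointer nor for branching over its possible values. We solve this by viewing digits as integer vectors. To branch, Spoiler queries a variable indexed by the sum of two digits and forgets one of the two, depending on the answer. Duplicator can cope with this because two spheres of equal radius that touch have a single point in common.

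Several ingredients are known. The pointer structure is the sink-of-dag principle underlying PLS [17], and Duplicator's use of fresh names resembles the argument of Atserias and Müller [5]. The use of spheres is the idea behind the constructions of Behrend [6] and Ruzsa and Szemerédi [20]. Disabling names at random is a form of relativization [4, 5, 10]. Closure operators on expanders come from [2, 19]. Lemma 6 adapts the simulation of RAMs by cyclic circuits, due to Heath, Kolesnikov and Ostrovsky [16] and Heath [15], to the rigid wiring of cube programs.

We now fix notation for Sections 4 and 5. Let $d=\lceil\sqrt{L/k}\,\rceil$. Adding unused coordinates, we give the addresses exactly $kd^2$ bits. Put
$$A=\{0,\dots,2^d-1\}^d,\qquad B=\{0,\dots,2^{d+1}-1\}^d .$$
We identify $\{0,1\}^{d^2}$ with $A$ and write addresses as $z=(z^1,\dots,z^k)\in A^k$. The symbol $+$ denotes addition in $\mathbb Z^d$, and $|\cdot|$ on vectors is the Euclidean norm. The letter $\rho$ ranges over $\{0,\dots,d4^d\}$.

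A *block* is a family of literals $X=(X_a)$ indexed by $A$, unless we say that it is indexed by $B$. Under an assignment, a block is *off* if all its literals are false, is *full* if all are true, and *shows* $a$ if exactly $X_a$ is true.

A *register* $S$ is a tuple $(S^1,\dots,S^k)$ of blocks of distinct variables. It shows $z$ if every $S^i$ shows $z^i$, and it is off if every $S^i$ is off. The position "$z$ on $S$" is $\{S^i_{z^i}\mid i\in[k]\}$.

## 4. The Gadgets

### 4.1. The Transfer

Let $\lambda\in\{0,1\}$. The *transfer* $\langle Y,W\Rightarrow X\rangle_{\lambda,\rho}$ has a *source* block $Y$, a *guard* block $W$ and a *target* block $X$. The source is indexed by $B$ if $\lambda=1$. The *implications* of the transfer are
$$Y_{a+\lambda b}\wedge W_b\to X_a\qquad(a,b\in A,\ |a-b|^2=\rho).$$
There are too many implications to list them, so the gadget processes one coordinate at a time. It has private auxiliary variables $H_{j,\beta}$ for $j\in[d]$, $0\le\beta<2^d$, and $T_{j,c,s}$ for $0\le j<d$, $c\in B$, $0\le s\le\rho$. Its clauses are
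$$W_b\to H_{j,b_j},\tag{1}$$
$$Y_c\to T_{0,c,0},\tag{2}$$
$$T_{j-1,c,s}\wedge H_{j,\beta}\to T_{j,c',s'}.\tag{3}$$
In (3), $c'$ is $c$ with $\lambda\beta$ subtracted from coordinate $j$, and $s'=s+(c'_j-\beta)^2$. For $j<d$ the clause is present if $c'\in B$ and $s'\le\rho$. For $j=d$ it is present if $c'\in A$ and $s'=\rho$, and its head $T_{d,c',\rho}$ stands for $X_{c'}$. The gadget has $2^{d^2+O(d)}$ clauses.

A *copy* $\langle Y,W\Rightarrow X\rangle$ is the union of the transfers $\langle Y,W\Rightarrow X\rangle_{0,\rho}$ over all $\rho$. Its implications are $Y_a\wedge W_b\to X_a$ for all $a,b\in A$.

**Lemma 8** (Spoiler's strategy on a transfer)**.** *Every implication has a regular width-3 derivation that resolves only on auxiliary variables of its transfer. Consequently, in a position of $k$ literals that contains the two premises of an implication, Spoiler can replace the source literal by the target literal.*

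*Proof.* Let $c^{(j)}$ agree with $a$ in the first $j$ coordinates and with $a+\lambda b$ in the others. Put $s_j=\sum_{i\le j}(a_i-b_i)^2$ and $T_j=T_{j,c^{(j)},s_j}$, so that $T_d=X_a$. Resolving (1) with (3) gives $T_{j-1}\wedge W_b\to T_j$ for every $j\in[d]$. Starting from (2) and resolving on $T_0,\dots,T_{d-1}$ gives the implication.

If $p'$ results from $p$ by the replacement, then $\neg p$ is the resolvent of $\neg p'$ and the implication on $X_a$. □

Given values of $Y$ and $W$, the *canonical* values of the auxiliary variables are the least ones that satisfy (1), (2), and (3) for $j<d$. The canonical values of the $H$-variables depend only on $W$. They are all false if $W$ is off and all true if $W$ is full. The canonical $T$-values are all false if $Y$ is off.

**Lemma 9** (Duplicator's assignments on a transfer)**.** *Let the $H$-variables have their canonical values. The gadget is satisfied in each of the following cases.*

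*(a) The guard has at most one true literal, all implications hold, and the $T$-values are canonical.*

*(b) The source is off and all $T$-variables are false.*

*(c) The source is full, all $T$-variables are true, and the guard is off or the target is full.*

*Proof.* In all three cases only (3) with $j=d$ needs checking, and for (b) and (c) this is immediate.

In case (a), if $W$ is off then all $H$-variables are false. If $W$ shows $b$, then $H_{j,\beta}$ is true only for $\beta=b_j$. Suppose that a clause (3) with $j=d$ and head $X_a$ has true premises. Tracing the canonical values back to (2) shows that $Y_{a+\lambda b}$ is true and $|a-b|^2=\rho$. Hence $X_a$ is true. □

### 4.2. The Fork

The *fork* has an input register $S$ and output registers $S_0,S_1$. It has private blocks $E^\rho$ and $F^\rho$ for every $\rho$, and a private block $Z$ indexed by $B$. We write $\neg Z$ for the block of negated literals. For all $\rho$ and all $3\le i\le k$, the fork contains
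$$\langle S^1,S^2\Rightarrow E^\rho\rangle_{0,\rho},\qquad\langle S^2,E^\rho\Rightarrow F^\rho\rangle,\tag{4}$$
$$\langle Z,F^\rho\Rightarrow S_1^1\rangle_{1,\rho},\qquad\langle F^\rho,S_1^1\Rightarrow S_1^2\rangle,\qquad\langle S^i,S_1^1\Rightarrow S_1^i\rangle,\tag{5}$$
$$\langle\neg Z,E^\rho\Rightarrow S_0^2\rangle_{1,\rho},\qquad\langle E^\rho,S_0^2\Rightarrow S_0^1\rangle,\qquad\langle S^i,S_0^2\Rightarrow S_0^i\rangle.\tag{6}$$

**Lemma 10** (Spoiler's strategy on a fork)**.** *From $z$ on $S$, Spoiler can reach one of the positions $z$ on $S_0$ and $z$ on $S_1$.*

*Proof.* Put $a=z^1$, $b=z^2$, $\rho=|a-b|^2$ and $p=\{S^i_{z^i}\mid i\ge3\}$. Using (4), Spoiler reaches $p\cup\{E^\rho_a,F^\rho_b\}$. The clause of this position is the resolvent, on $Z_{a+b}$, of the clauses of
$$p\cup\{Z_{a+b},F^\rho_b\}\qquad\text{and}\qquad p\cup\{E^\rho_a,\neg Z_{a+b}\}.$$
Both positions have $k$ literals. From the first he reaches $z$ on $S_1$ by applying (5) from left to right. From the second he reaches $z$ on $S_0$ by (6). □

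**Lemma 11** (Duplicator's assignments on a fork)**.** *Suppose that all three registers are off, or that $S$ and $S_\sigma$ show $z$ and $S_{1-\sigma}$ is off. Then the private blocks can be assigned so that all implications hold and every guard has at most one true literal.*

*Proof.* In the first case set all private blocks off. Then all guards are off.

In the second case put $a=z^1$, $b=z^2$ and $\rho=|a-b|^2$. Let $E^\rho$ show $a$, let $F^\rho$ show $b$, and let the other $E$- and $F$-blocks be off. Set $Z_{a+b}=\sigma$. For $c\ne a+b$, make $Z_c$ true exactly if $|c-2a|^2=\rho$. The implications with $\lambda=0$ clearly hold. Among the others we only need to consider those with a true guard literal.

In (5) these are $Z_c\wedge F^\rho_b\to(S_1^1)_{c-b}$ with $|c-2b|^2=\rho$. For $c=a+b$ the implication holds by the choice of $Z_{a+b}$. For $c\ne a+b$ the parallelogram law gives
$$|c-2a|^2+|c-2b|^2=2|c-a-b|^2+2|a-b|^2>2\rho .$$
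Hence $|c-2a|^2>\rho$, and $Z_c$ is false.

In (6) they are $\neg Z_c\wedge E^\rho_a\to(S_0^2)_{c-a}$ with $|c-2a|^2=\rho$. For $c=a+b$ the implication again holds by the choice of $Z_{a+b}$. For $c\ne a+b$ the variable $Z_c$ is true. □

### 4.3. The Link

A *link* leads from a register $S$ to a register $R$ and has a mask $e$. Define $\tilde R^i_a=R^i_{a\oplus e^i}$, so that $\tilde R$ shows $z$ exactly if $R$ shows $z\oplus e$. The link has a private block $G$ and consists of the copies
$$\langle S^1,S^2\Rightarrow G\rangle,\qquad\langle S^i,S^2\Rightarrow\tilde R^i\rangle\ \ (4\le i\le k),\qquad\langle S^2,S^3\Rightarrow\tilde R^2\rangle,\tag{7}$$
$$\langle S^3,G\Rightarrow\tilde R^3\rangle,\tag{8}$$
$$\langle G,\tilde R^2\Rightarrow\tilde R^1\rangle.\tag{9}$$
Applying them in this order, Spoiler can reach $z\oplus e$ on $R$ from $z$ on $S$. The detour through $G$ is needed for the length lower bound.

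### 4.4. The Test

A *test* on a register $R$ belongs to a condition $z_j=\beta$. Let bit $j$ lie in digit $i$. Put $i'=1$ if $i=2$, and $i'=2$ otherwise. The gadget has one private variable $J$ and the clauses
$$R^{i'}_b\to J\quad(b\in A),\qquad\neg R^i_a\vee\neg J\quad(a\in A\text{ meets the condition}).\tag{10}$$
If $z_j=\beta$, resolving on $J$ gives a subclause of the clause of $z$ on $R$.

## 5. The Reduction

### 5.1. The Formula

We take the graph of names from the following result.

**Theorem 12** (Guruswami, Umans, Vadhan [14, Theorem 3.3])**.** *Let $D$ be a prime and $\nu,h\ge2$. Identify $U=\mathbb F_D^\nu$ with the polynomials of degree less than $\nu$, and fix an irreducible polynomial $\psi$ of degree $\nu$. Put*
$$N(f)=\bigl\{\bigl(y,f(y),(f^h\bmod\psi)(y),\dots,(f^{h^{\nu-2}}\bmod\psi)(y)\bigr)\mid y\in\mathbb F_D\bigr\}\subseteq U .$$
*Then $|N(I)|\ge(D-(\nu-1)^2(h-1))\,|I|$ for every $I\subseteq U$ with $|I|\le h^{\nu-1}$, where $N(I)=\bigcup_{f\in I}N(f)$.*

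Choose the constant $\nu$ so that $(\nu+1)/(\nu-1)\le1+\eta/2$, and let $h=\lceil(66K)^{1/(\nu-1)}\rceil$. Let $D$ be a prime between $c_\nu h|P|$ and $2c_\nu h|P|$, for a sufficiently large constant $c_\nu$. Then $|N(u)|=D$ for all $u\in U$, and
$$|N(I)|\ge\tfrac{15}{16}D|I|\ \text{ for }|I|\le66K,\qquad D\ge4|P|+4,\qquad|U|\exp(-D/48)\le\tfrac14.\tag{11}$$
The elements of $U$ are the names. Fix a start name $u_0$. The formula $\Gamma$ has a register $R(u,q)$ for every name $u$ and predicate $q$, and consists of the following parts.

- There are unit clauses asserting the literals of $0$ on $R(u_0,g)$.
- For every name $u$ and test rule with head $q$, there is the corresponding test on $R(u,q)$.
- For every name $u$ and step rule $r=(q;q_0,e_0;q_1,e_1)$, there is a binary tree of forks with root register $R(u,q)$. All its other registers are new. Its leaves are registers $S(u,r,\sigma,v)$, one for each $\sigma\in\{0,1\}$ and $v\in N(u)\setminus\{u\}$.
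- From each leaf $S(u,r,\sigma,v)$ a link with mask $e_\sigma$ leads to $R(v,q_\sigma)$.

A fork, link or test has at most $k2^{d^2+O(d)}$ clauses, and there are $O(|U|D|P|)$ of them. We have $|U|D=O(|P|^{\nu+1}K^{1+\eta/2})$ and $d^2+O(d)\le(1+\eta/2)L/k+O_\eta(1)$. The prime $D$ and the polynomial $\psi$ can be found by exhaustive search in time $|U|\,\mathrm{polylog}|U|$. After that, each clause takes time polynomial in $k$, $|P|$ and $\log K$. This gives the size and time bounds of Lemma 7.

**Lemma 13** (Spoiler's global strategy)**.** *If $P$ accepts, then $\Gamma$ has a refutation of width at most $k$, which is regular if $P$ is acyclic.*

*Proof.* For every atom $q(z)$ of finite height and every name $u$, we derive the clause of $z$ on $R(u,q)$. We use induction on the height. For height 0 the test gadget does this.

Otherwise some step rule $r$ derives $q(z)$ from two atoms of smaller height. By Lemma 10, Spoiler reaches $z$ on some leaf $S(u,r,\sigma,v)$. From there he reaches $z\oplus e_\sigma$ on $R(v,q_\sigma)$, and the induction hypothesis applies. Finally, resolve the clause of $0$ on $R(u_0,g)$ with the unit clauses.

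Write this refutation as a tree and follow a path from the empty clause. The path first resolves on one variable in each block that it passes. It may then enter the derivation of one implication or test, where it resolves only on private variables of that gadget, without repetition. If $P$ is acyclic, the path meets each predicate at most once and therefore passes each block at most once. So the refutation is regular. □

### 5.2. Disabling Names

We give every variable an *owner*, which is a name.

- The name $u$ owns the registers $R(u,q)$, the variables $J$ of their tests, and all blocks in the trees of forks rooted at them.
- The block $G$ of a link into $R(v,q)$ is owned by $v$.
- In a transfer, the $T$-variables have the owner of the source, and the $H$-variables have the owner of the guard.

We also colour all literals red or blue, so that complementary literals get opposite colours. The variables in the second block of every register and in the blocks $F^\rho$ are red. The variables in all other blocks of registers and in $E^\rho$, $Z$ and $G$ are blue. Thus $\neg Z$ is red. The $T$-variables have the colour of the source, the $H$-variables that of the guard, and $J$ that of $R^{i'}$.

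To *disable* a name with a colour means to make all literals that it owns true if they have this colour, and false otherwise. Names that are not disabled are *free*.

From now on fix a refutation $\Pi$ of width at most $K$ or of length at most $2^K$. For a clause $\gamma$, let $\mathrm{own}(\gamma)$ consist of $u_0$ and the owners of the variables of $\gamma$.

**Lemma 14.** *One can disable some names other than $u_0$ so that*

- *every $N(u)$ contains at most $D/8$ disabled names, and*
- *every clause $\gamma$ of $\Pi$ that is not satisfied by the resulting partial assignment has $|\mathrm{own}(\gamma)|\le32K$.*

*Proof.* Treat the names other than $u_0$ independently. Disable each with red with probability $1/32$, and with blue with probability $1/32$. By the Chernoff bound and (11), the first condition fails with probability at most $|U|\exp(-D/48)\le1/4$.

If $\Pi$ has width at most $K$, the second condition always holds. Otherwise, note that a clause with at least $32K$ owners besides $u_0$ remains unsatisfied with probability at most $(31/32)^{32K}\le\exp(-K)$. So the second condition fails with probability at most $2^K\exp(-K)<3/4$. □

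Fix such a choice. Write $N[C]=N(C)\cup C$. A set $C$ of names is *closed* if $|N(u)\cap N[C]|\le D/2$ for all $u\notin C$. Intersections of closed sets are closed, so every set $I$ has a least closed superset $\mathrm{cl}(I)$. The operator $\mathrm{cl}$ is monotone.

**Lemma 15.**

1. *If $1\le|I|\le33K$, then $|\mathrm{cl}(I)|<2|I|$.*
2. *Let $C$ be closed, and let $I$ be disjoint from $C$ with $|I|\le66K$. Then $I$ can be ordered as $u_1,\dots,u_s$ so that each $N(u_i)$ contains at least $|P|$ free names outside $N[C\cup\{u_1,\dots,u_{i-1}\}]\cup\{u_i\}$.*

*Proof.* (1) The closure is obtained by repeatedly adding a name that violates closedness. Each addition increases $|N[\cdot]|$ by at most $D/2+1$. After $|I|$ additions we would have $2|I|$ names with at most $(3D/2+2)|I|<\frac{15}{8}D|I|$ neighbours. This contradicts (11).

(2) Let $I$ be nonempty. At least $2|N(I)|-D|I|\ge\frac78D|I|$ names lie in $N(u)$ for exactly one $u\in I$. At most $|I|$ of them belong to $I$. Hence for some $u\in I$, the set $N(u)$ has at least $7D/8-1$ elements outside $N[I\setminus\{u\}]\cup\{u\}$. At most $D/2$ of these lie in $N[C]$, and at most $D/8$ are disabled. This leaves $D/4-1\ge|P|$ names. Put $u$ last and continue with $I\setminus\{u\}$. □

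### 5.3. Duplicator's Strategy

A *state* consists of a set $C\ni u_0$ of names, together with labels and selections as follows.

- Some free names in $N[C]$ are *labelled* with atoms. The name $u_0$ is labelled $g(0)$.
- For each $u\in C$ with a label $q(z)$, and each step rule $r=(q;q_0,e_0;q_1,e_1)$, one leaf $S(u,r,\sigma,v)$ is *selected*. Its name $v$ is labelled $q_\sigma(z\oplus e_\sigma)$. No other leaves are selected.

A state determines a total assignment $\alpha$. Variables with a disabled owner have the values fixed above. The variables owned by a free name $u$ are set as follows.

- $R(u,q)$ shows $z$ if $u$ is labelled $q(z)$, and is off otherwise. The variable $J$ of a test on $R(u,q)$ is true exactly if this register is not off.
- The registers on the path from $R(u,q)$ to a selected leaf show $z$. All other non-root registers in the trees of $u$ are off.
- The private blocks of each fork are set by Lemma 11. The lemma applies everywhere, except possibly to root forks of a labelled name $u\notin C$. There we set the private blocks off.
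- For a link from a leaf $S(u',r,\sigma,u)$, the block $G$ takes the values of $\tilde R^1$ if $u'$ is free, and is off otherwise.
- Auxiliary variables of transfers take their canonical values.

**Lemma 16.**

1. *The values of the variables owned by a free name $u$ depend only on the label of $u$ and on the selected leaves owned by $u$.*
2. *If $\alpha$ falsifies a clause $\gamma\in\Gamma$ with $\mathrm{own}(\gamma)\subseteq C$, then some label has height 0.*

*Proof.* (1) This is clear except for the $T$-variables of (8), the only transfers whose source and guard have different owners. If the leaf is not selected, the source is off and these variables are false. If it is selected and $u$ is labelled $q(z)$, then the source shows $z^3$ and the guard shows $z^1$.

(2) The unit clauses are satisfied. Next consider a transfer. Its $H$-values are canonical, whether or not their owner is disabled.

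Suppose first that the owner of the source is disabled. If the source is off, Lemma 9(b) applies. Otherwise the source is full and the $T$-variables are true. We check the remaining condition of Lemma 9(c).

- In (4), (5), (6) and (9), the target has the owner and the colour of the source. So it is full.
- In (7), the guard has the owner of the source and the opposite colour. So it is off.
- In (8), let $v$ own the guard $G$ and the target. If $v$ is free, then $G$ is off by definition. If $v$ is disabled, then $G$ and the target are both off or both full, since both are blue.

Now suppose that the owner $u$ of the source is free. If the source is off, Lemma 9(b) applies again, so assume it is not.

- For a transfer in a fork, Lemmas 11 and 9(a) apply unless $u\notin C$. In that case $u$ owns all variables of the transfer, so $\gamma$ is not among its clauses.
- In (7) and (8), the leaf is selected. Then $S$ and $\tilde R$ show the same address $z$, and $G$ shows $z^1$. Lemma 9(a) applies.
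- In (9), the source has the values of the target, and the guard has at most one true literal. Lemma 9(a) applies.

Thus $\gamma$ is one of the clauses (10). A disabled owner satisfies these, because $J$ has the colour of $R^{i'}$ and not that of $R^i$. A free owner falsifies one only if the test rule yields its label. □

**Lemma 17** (Duplicator's global strategy)**.** *The depth of $\Pi$ is at least $h(P)/(66K)$.*

*Proof.* We walk in $\Pi$ from the empty clause to a clause of $\Gamma$. At the current clause $\gamma$ we maintain a state with $C=\mathrm{cl}(\mathrm{own}(\gamma))$ whose assignment falsifies $\gamma$.

Duplicator *serves* a name $u$ labelled $q(z)$ as follows. For each step rule $r$ with head $q$, she takes a premise $q_\sigma(z\oplus e_\sigma)$ of maximum height. She puts it as a label on a free and so far unlabelled name $v\in N(u)$, and selects $S(u,r,\sigma,v)$. The height of each new label is at least the height of $q(z)$ minus 1, where $\infty-1=\infty$.

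Initially $C=\mathrm{cl}(\{u_0\})=\{u_0\}$, by Lemma 15(1). Duplicator labels $u_0$ with $g(0)$ and serves it. There are enough free names for this by Lemma 14.

Now let $\gamma$ be derived by resolving on a variable with owner $u$. Since $\alpha$ falsifies $\gamma$, Lemma 14 gives $|\mathrm{own}(\gamma)|\le32K$. Hence
$$C'=\mathrm{cl}(\mathrm{own}(\gamma)\cup\{u\})$$
has fewer than $66K$ elements. Order $C'\setminus C$ by Lemma 15(2), and add its elements $u_i$ to the state one at a time. If $u_i$ is labelled when its turn comes, Duplicator serves it with the names provided by that lemma. These names are unlabelled, because all labels lie in $N[C\cup\{u_1,\dots,u_{i-1}\}]$. They are also different from $u_i$ and from all names added before. So we obtain a state on $C'$ in which the labels and selections of the names in $C$ are unchanged.

By Lemma 16(1), the new assignment still falsifies $\gamma$. It therefore falsifies one of the two premises of $\gamma$, say $\gamma'$. Put $C''=\mathrm{cl}(\mathrm{own}(\gamma'))\subseteq C'$. Erase the selections of names outside $C''$ and the labels of names outside $N[C'']$. The result is a state on $C''$, and by Lemma 16(1) it still falsifies $\gamma'$. We move to $\gamma'$.

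Each step serves at most $66K-1$ names. So after $t\ge1$ steps every label has height at least $h(P)-1-(66K-1)t\ge h(P)-66Kt$. When the walk arrives at a clause of $\Gamma$, some label has height 0 by Lemma 16(2). Hence $h(P)\le66Kt$. □

*Proof of the Second Main Lemma (Lemma 7).* The size and time bounds were shown in Section 5.1. Statement 1 is Lemma 13 and statement 2 is Lemma 17. □

## 6. The Length and Depth of Narrow Proofs

Berkholz [8] constructed formulas with $O(n)$ variables and $O(n^2)$ clauses whose width-$k$ refutations have depth $\Omega(n^{k-1})$. These formulas have refutations of constant length in width $k+1$. Atserias, Lauria and Nordström [4] proved a length bound $n^{\Omega(k)}$ that holds for refutations of every width.

Two recent results give depth bounds that exceed the formula size and tolerate some extra width. Those of de Rezende, Fleming, Janett, Nordström and Pang [11] allow the width to grow by a small constant factor. Göös, Maystre, Risse and Sokolov [13] give formulas of width $O(\log n)$ that need depth $n^{\Omega(\log n/\log w)}$ in width $w$. Theorem 5 attains the optimal exponent for every constant $k\ge3$ and tolerates polynomial width.

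*Proof of Theorem 5.* We use a cube program that counts. With $O(L)$ rules, define predicates $c_0,\dots,c_L$ such that $c_j(z)$ is derivable exactly if the binary number $z$ has precisely $j$ trailing ones. Add the rules
$$g(z)\leftarrow c_L(z)\wedge c_L(z),\qquad g(z)\leftarrow c_j(z)\wedge g\bigl(z\oplus(2^{j+1}-1)\bigr)\quad(0\le j<L).$$
For $z<2^L-1$, the atom $g(z)$ can be derived from $g(z+1)$ and in no other way. So $2^L-1\le h(P)<\infty$.

We may assume $\varepsilon\le1$. Apply Lemma 7 with
$$\eta=\delta=\frac{\varepsilon}{4k},\qquad L=\lfloor(k-\varepsilon/2)\log_2m\rfloor,\qquad K=\lceil m^\delta\rceil .$$
The formula has at most $m^{1-\delta^2}\mathrm{polylog}\,m$ clauses, and we pad it to $m$ clauses. It has a refutation of width $k$. For large $m$ the depth bound is $(2^L-1)/(66K)\ge m^{k-\varepsilon}$. The last claim follows because length is at least depth and $2^{m^\delta}\ge m^k$. □

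The same program, with the parameters from the proof of Theorem 4, gives an exponential trade-off. The resulting formulas have $m$ clauses and a refutation of width at most $m^\varepsilon$. Every refutation of width at most $m^{1-\varepsilon}$, or of length at most $2^{m^{1-\varepsilon}}$, has depth $2^{m^{\Omega(1)}}$.

## A. Proof of the First Main Lemma

As in [15, 16], we first arrange that every stored item is read only once, and then route the reads through a network that works online. In this appendix we identify $\{0,1\}^L$ with $\{0,\dots,2^L-1\}$. "Polynomial" refers to the length of the input of Lemma 6.

### A.1. Reading Only Once

We construct $L=t+O(\log w)$, a string $x_0$ of polynomial length, and polynomial size circuits $\mathrm{addr}$ and $\mathrm{next}$. With $T=2^{L-1}$, they define *records* $x_z$ of that length by
$$\pi(s)=\mathrm{addr}(s,x_s)\quad(s<T),\qquad x_{s+1}=\mathrm{next}(s,x_s,x_{\pi(s)})\quad(s<T-1),$$
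and $x_z=0\cdots0$ for $z\ge T$. They will have three properties:

- $\pi(s)\le s$ or $\pi(s)=T+s$;
- $\pi$ is injective;
- the first bit of $x_{T-1}$ is 1 exactly if $M$ accepts within $2^t$ steps.

Represent the memory of $M$ as a binary tree of depth $w$, with the words at its leaves. A missing subtree stands for zeros. A record contains an acceptance bit, the registers, the program counter, a step counter, a pointer to the root, scratch space for one path, and room for one tree node. A pointer to a node is the index of the record in which the node was written.

To execute a load or store, read the path from the root towards the addressed leaf, one node per step, into the scratch space. Then write a new, possibly updated copy of the path, from the bottom up, into the next $w+1$ records. The old path is now unreachable from the root, so no record is requested twice. A step $s$ that needs no node requests the dummy record $T+s$.

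Each instruction takes $O(w)$ steps. Once $M$ halts or exceeds $2^t$ instructions, the simulation idles. So $T=O(w2^t)$ suffices.

### A.2. Routing

Let $s<T$ and $0\le i\le L$. Define the $L$-bit number $p_i(s)$ as follows. Its leading $i$ bits are those of $\pi(s)$. Its other $L-i$ bits hold the number of $s'<s$ for which $\pi(s')$ has the same leading $i$ bits. This number fits because $\pi$ is injective. Each $p_i$ is injective, $p_0(s)=s$ and $p_L(s)=\pi(s)$.

For $i<L$, let $b_i(s)$ be the $(i+1)$-st leading bit of $\pi(s)$. For $0\le j\le L$, let $p_{i,j}(s)$ be $p_i(s)$ with its $j$ lowest bits replaced by those of $p_{i+1}(s)$. The next lemma is the classical packing property of butterfly networks.

**Lemma 18.** *For all $i<L$ and $j\le L$, the map $s\mapsto(b_i(s),p_{i,j}(s))$ is injective.*

*Proof.* Suppose that $s'<s$ have the same image. The leading $i$ bits of $p_{i,j}$ are those of $\pi$. So $\pi(s)$ and $\pi(s')$ share their leading $i+1$ bits. Counting the requests between $s'$ and $s$ gives
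$$0<p_{i+1}(s)-p_{i+1}(s')\le p_i(s)-p_i(s').$$
The right side is less than $2^j$, because $p_i(s)$ and $p_i(s')$ agree outside their $j$ lowest bits. But $p_{i+1}(s)\equiv p_{i+1}(s')\pmod{2^j}$, a contradiction. □

The *route* of $s$ is the sequence of *stations* $(i,j,b_i(s),p_{i,j}(s))$, in lexicographic order of $(i,j)$. It starts at address $s$ and ends at address $\pi(s)$. Consecutive addresses differ in at most one bit. By Lemma 18, different routes share no station.

### A.3. The Program

We first work with *cells* $V(z)$ that hold strings, for polynomially many symbols $V$. A *string rule* fills $V(z)$ from at most two premise cells $V'(z\oplus e')$ and $V''(z\oplus e'')$. It is given by polynomial size circuits $\varphi$ and $f$, which read $z$ and the contents of the premises. If the premises are filled and $\varphi=1$, then $V(z)$ receives the value of $f$.

Premises at $z-1$ are available. Indeed, $z-1=z\oplus(2^j-1)$ for some $j$, so we can use one rule for each $j$ and let $\varphi$ check this equation.

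For $z<2^L$, $s<T$, $i<L$ and $j\le L$, the *intended contents* are listed below. All other cells are meant to stay empty.

| Cell | Intended content |
|---|---|
| $\mathrm{Rec}(z)$ | $x_z$ |
| $\mathrm{Req}_i(p_i(s))$ | $\pi(s)$ |
| $\mathrm{Cnt}_i(p_i(s))$ | for $b=0,1$, the number of $s'\le s$ such that $\pi(s')$ starts with the leading $i$ bits of $\pi(s)$ followed by $b$ |
| $\mathrm{Pkt}_{i,j,b_i(s)}(p_{i,j}(s))$ | $\pi(s)$ and $p_{i+1}(s)$ |
| $\mathrm{Ans}_{i,j,b_i(s)}(p_{i,j}(s))$ | $x_{\pi(s)}$ |

A packet cell, together with its indices and address, determines the next station of its route. So each item below can be expressed by polynomially many string rules.

1. Fill $\mathrm{Rec}(0)$, and $\mathrm{Rec}(z)$ for $z\ge T$, without premises.
2. For $z<T$, compute $\mathrm{Req}_0(z)$ from $\mathrm{Rec}(z)$ by $\mathrm{addr}$.
3. If the $L-i$ lowest bits of $z$ are zero, compute $\mathrm{Cnt}_i(z)$ from $\mathrm{Req}_i(z)$. Otherwise compute it from $\mathrm{Req}_i(z)$ and $\mathrm{Cnt}_i(z-1)$.
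4. Compute $\mathrm{Pkt}_{i,0,b}(z)$ from $\mathrm{Req}_i(z)$ and $\mathrm{Cnt}_i(z)$, where $b$ must be the $(i+1)$-st leading bit of the request.
5. Copy a packet with $j<L$ to its next station. For $i<L-1$, compute $\mathrm{Req}_{i+1}(z)$ from $\mathrm{Pkt}_{i,L,b}(z)$.
6. If $\mathrm{Pkt}_{L-1,L,b}(z)$ is filled, copy $\mathrm{Rec}(z)$ to $\mathrm{Ans}_{L-1,L,b}(z)$. At every other station with a filled packet cell, copy the answer from the next station.
7. For $0<z<T$ and either $b$, compute $\mathrm{Rec}(z)$ from $\mathrm{Rec}(z-1)$ and $\mathrm{Ans}_{0,0,b}(z-1)$ by $\mathrm{next}$.

Every cell in the table other than a record belongs to a single $s$. Therefore a rule whose premises have their intended contents writes only an intended content.

Conversely, all intended contents get written, by induction on $s$. Suppose that $\mathrm{Rec}(0),\dots,\mathrm{Rec}(s)$ and the cells of all earlier requests are filled. Rules 2–5 carry request $s$ along its route, since rule 3 refers only to an earlier request. The cell $\mathrm{Rec}(\pi(s))$ is filled, because $\pi(s)\le s$ or $\pi(s)\ge T$. Rule 6 carries its content back, and rule 7 fills $\mathrm{Rec}(s+1)$ if $s+1<T$.

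It remains to pass from strings to bits. Introduce a predicate $[V,l,\beta]$ saying that bit $l$ of $V(z)$ is $\beta$. For each string rule, evaluate $\varphi$ and $f$ gate by gate as in Section 2.2. An input wire that reads bit $l$ of $V'(z\oplus e')$ obtains its value $\beta$ from $[V',l,\beta](z\oplus e')$ by a step rule. Add the rules
$$[V,l,\beta](z)\leftarrow[\varphi,1](z)\wedge[f_l,\beta](z),$$
where $f_l$ is the $l$-th output wire of $f$.

We make $\varphi$ read at least one bit of every premise, by conjoining a tautology in that bit. A gate receives a value only when both of its inputs have one, so $[\varphi,1](z)$ is derivable only if every premise has a derivable bit. Induction on derivations now shows that $[V,l,\beta](z)$ is derivable only if $V(z)$ has an intended content whose bit $l$ is $\beta$. The converse follows by simulating the string rules.

Finally, derive $g(z)$ from $[\mathrm{Rec},1,1](z\oplus(T-1))$. Then $g(0)$ is derivable exactly if the first bit of $x_{T-1}$ is 1. The whole program can be written down in polynomial time. This proves Lemma 6. □

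## References

[1] A. Adachi, S. Iwata, and T. Kasai, "Some combinatorial game problems require $\Omega(n^k)$ time," *J. ACM*, vol. 31, 1984.

[2] M. Alekhnovich and A. Razborov, "Lower bounds for polynomial calculus: non-binomial case," in *Proc. FOCS*, 2001.

[3] A. Atserias and V. Dalmau, "A combinatorial characterization of resolution width," *J. Comput. Syst. Sci.*, vol. 74, 2008.

[4] A. Atserias, M. Lauria, and J. Nordström, "Narrow proofs may be maximally long," *ACM Trans. Comput. Log.*, vol. 17, 2016.

[5] A. Atserias and M. Müller, "Automating resolution is NP-hard," *J. ACM*, vol. 67, 2020.

[6] F. A. Behrend, "On sets of integers which contain no three terms in arithmetical progression," *Proc. Natl. Acad. Sci. USA*, vol. 32, 1946.

[7] E. Ben-Sasson and A. Wigderson, "Short proofs are narrow – resolution made simple," *J. ACM*, vol. 48, 2001.

[8] C. Berkholz, "On the complexity of finding narrow proofs," in *Proc. FOCS*, 2012. arXiv:1204.0775.

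[9] C. Berkholz, "Lower bounds for existential pebble games and $k$-consistency tests," in *Proc. LICS*, 2012.

[10] S. Dantchev and S. Riis, "On relativisation and complexity gap for resolution-based proof systems," in *Proc. CSL*, 2003.

[11] S. F. de Rezende, N. Fleming, D. A. Janett, J. Nordström, and S. Pang, "Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and Weisfeiler–Leman," arXiv:2411.14267, 2024.

[12] W. F. Dowling and J. H. Gallier, "Linear-time algorithms for testing the satisfiability of propositional Horn formulae," *J. Logic Programming*, vol. 1, 1984.

[13] M. Göös, G. Maystre, K. Risse, and D. Sokolov, "Supercritical tradeoffs for monotone circuits," arXiv:2411.14268, 2024.

[14] V. Guruswami, C. Umans, and S. Vadhan, "Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes," *J. ACM*, vol. 56, 2009.

[15] D. Heath, "Parallel RAM from cyclic circuits," arXiv:2309.05133, 2023.

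[16] D. Heath, V. Kolesnikov, and R. Ostrovsky, "Tri-state circuits: a circuit model that captures RAM," in *Proc. CRYPTO*, 2023.

[17] D. S. Johnson, C. H. Papadimitriou, and M. Yannakakis, "How easy is local search?" *J. Comput. Syst. Sci.*, vol. 37, 1988.

[18] OpenAI, "Unconditional time lower bounds for Weisfeiler–Leman equivalence," preprint, github.com/openai/math, 2026.

[19] A. Razborov, "A new kind of tradeoffs in propositional proof complexity," *J. ACM*, vol. 63, 2016.

[20] I. Z. Ruzsa and E. Szemerédi, "Triple systems with no six points carrying three triangles," in *Combinatorics (Keszthely, 1976)*, North-Holland, 1978.

[21] A. Urquhart, "Hard examples for resolution," *J. ACM*, vol. 34, 1987.
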